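# On Nonlinear Instability and the Energy Principle for Ideal Compressible MHD Fluids in Bounded Domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider smooth static equilibria of ideal compressible magnetohydrodynamics (MHD) inside a perfectly conducting wall. We prove that an equilibrium with nested flux surfaces is nonlinearly unstable whenever the potential energy of Bernstein, Frieman, Kruskal and Kulsrud takes a negative value: there are perturbations, arbitrarily small in every Sobolev norm, whose solutions stay smooth and reach a fixed size in $L^1$. No symmetry, unstable eigenvalue or spectral gap is assumed. The initial data come from a linear solution by an iterative correction that enforces the compatibility conditions of all orders. This correction rests on a regularity theory for the non-elliptic force operator. For equilibria with arbitrary field lines we prove Lyapunov instability in $H^3$.

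## 1. Introduction

An inviscid, perfectly conducting, compressible fluid in a smooth bounded domain $\Omega\subset\mathbb R^3$ obeys the ideal MHD equations

$$
\begin{cases}
\rho_t+\operatorname{div}(\rho v)=0,\\
\rho(v_t+v\cdot\nabla v)+\nabla(p+|B|^2/2)=B\cdot\nabla B-\rho\nabla\Phi,\\
p_t+v\cdot\nabla p+\gamma p\operatorname{div}v=0,\\
B_t+v\cdot\nabla B=B\cdot\nabla v-B\operatorname{div}v,\qquad \operatorname{div}B=0.
\end{cases}\tag{1.1}
$$

Here $\rho$, $v$, $p$ and $B$ are the density, velocity, pressure and magnetic field, $\gamma>1$, and $\Phi\in C^\infty(\overline\Omega)$ is a given potential, possibly zero. Let $n$ be the outer normal. We call a vector field $\xi$ *tangent* if $\xi\cdot n=0$ on $\partial\Omega$. At a perfectly conducting wall, $v$ and $B$ are tangent.

Throughout the paper, $(\bar\rho,\bar p,\bar B)\in C^\infty(\overline\Omega)$ is a static equilibrium. This means that $\bar B$ is tangent and, with $\bar\Pi:=\bar p+|\bar B|^2/2$ and $D:=\bar B\cdot\nabla$,

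$$
\bar\rho,\bar p>0\ \text{ on }\overline\Omega,\qquad \operatorname{div}\bar B=0,\qquad \nabla\bar\Pi=D\bar B-\bar\rho\nabla\Phi. \tag{1.2}
$$

Write the perturbation as $U=(u,w)$, where $u=v$ and $w=(\varrho,\sigma,b)=(\rho-\bar\rho,p-\bar p,B-\bar B)$. It solves

$$
\bar\rho u_t-\mathcal Gw=\mathcal N_1(U),\qquad w_t-\mathcal Tu=\mathcal N_2(U),\qquad \operatorname{div}b=0,\qquad u,b\text{ tangent}, \tag{1.3}
$$

where

$$
\begin{aligned}
\mathcal Gw&:=-\nabla(\sigma+\bar B\cdot b)+Db+b\cdot\nabla\bar B-\varrho\nabla\Phi,\\
\mathcal Tu&:=\big(-\operatorname{div}(\bar\rho u),\ -u\cdot\nabla\bar p-\gamma\bar p\operatorname{div}u,\ Du-u\cdot\nabla\bar B-\bar B\operatorname{div}u\big),\\
\mathcal N_1&:=b\cdot\nabla b-\nabla|b|^2/2-\varrho u_t-(\bar\rho+\varrho)u\cdot\nabla u,\\
\mathcal N_2&:=\big(-\operatorname{div}(\varrho u),\ -u\cdot\nabla\sigma-\gamma\sigma\operatorname{div}u,\ b\cdot\nabla u-u\cdot\nabla b-b\operatorname{div}u\big).
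\end{aligned}
$$

We refer to (1.3) as the MHD problem, and abbreviate its two evolution equations as $\mathbb LU=\mathcal N(U)$. A classical solution is a $C^1$ solution with $\rho,p>0$.

For a smooth tangent displacement $\xi$, twice the potential energy is

$$
W(\xi):=-\int_\Omega\xi\cdot\mathcal G\mathcal T\xi
=\int_\Omega\Big(|D\xi-\bar B\operatorname{div}\xi|^2+\gamma\bar p(\operatorname{div}\xi)^2+2(\xi\cdot\nabla\bar\Pi)\operatorname{div}\xi+H\xi\cdot\xi\Big),\tag{1.4}
$$

where $H:=\nabla^2\bar\Pi+\bar\rho\nabla^2\Phi$; see Section 2.2. The energy principle of Bernstein–Frieman–Kruskal–Kulsrud [1] declares the equilibrium unstable if $W$ takes a negative value, that is, if

$$
\Lambda^2:=\sup_{\xi\ne0}\frac{-W(\xi)}{\int_\Omega\bar\rho|\xi|^2}>0. \tag{1.5}
$$

The supremum is finite, and we take $\Lambda>0$.

This is the standard stability test in magnetic confinement [9]. Laval–Mercier–Pellat [18] showed that (1.5) yields exponential growth for the linearized problem. For the nonlinear ideal equations, Hwang [16] proved gravity-driven instability of stratified incompressible equilibria in a periodic domain. Bian–Guo–Tice [3] constructed growing linear modes of the Z-pinch, and Bian [2] recently passed from linear to nonlinear instability for cylindrical plasma columns. Choi [5] treated two-dimensional inertial MHD using an isolated eigenvalue. The unstable manifold theorems for fluid equations in [19, 20, 25] assume an exponential dichotomy.

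As far as we know, it has remained open whether (1.5) implies nonlinear instability in general geometry, even for axisymmetric tokamaks. There are three obstacles. The force operator $\mathcal G\mathcal T$ has a large essential spectrum [15], so $\Lambda^2$ need not be an eigenvalue and there need be no spectral gap. The operator is not elliptic, so its unstable states have no evident smoothness. Finally, smooth solutions require the nonlinear compatibility conditions

$$
\partial_t^ju|_{t=0}\cdot n=0\quad\text{on }\partial\Omega,\qquad j=0,1,2,\dots, \tag{1.6}
$$

where the time derivatives are computed from (1.3). The data of a linear solution violate them in general.

Jiang–Zhao [17] overcame the last obstacle for the viscous Rayleigh–Taylor problem. They added to the data of a growing mode a higher-order correction, found by iterating steady Stokes problems. Like them, we add a higher-order correction to a linear solution; here (1.6) follows from constructing an exact solution from $t=-\infty$. Our correction uses the resolvent problem of the force operator, and our main task is to supply its regularity theory.

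### 1.1. Main results

We write $\|\cdot\|_m$ for the norm of $H^m(\Omega)$ and $\langle\tau\rangle:=\sqrt{1+\tau^2}$. Let $\varphi_\tau$ be the field line flow, so that $\partial_\tau\varphi_\tau=\bar B\circ\varphi_\tau$ and $\varphi_0=\mathrm{id}$. It consists of volume-preserving diffeomorphisms of $\overline\Omega$. Our geometric assumption is that field lines separate at most polynomially:

$$
\|\nabla\varphi_\tau\|_{L^\infty(\Omega)}\le C\langle\tau\rangle^{N}\quad\text{for some }C,N\text{ and all }\tau\in\mathbb R. \tag{1.7}
$$

**Theorem 1.1.** *Assume (1.2), (1.5) and (1.7), and let $\lambda\in(\Lambda/2,\Lambda)$.*

*(1) The MHD problem has a solution $U\in C^\infty((-\infty,0]\times\overline\Omega)$ such that, with positive constants $c$ and $C_m$,*

$$
\|U(t)\|_m\le C_me^{\lambda t},\qquad \|u(t)\|_0,\ \|w(t)\|_0\ge ce^{\Lambda t}\qquad(t\le0,\ m\ge0). \tag{1.8}
$$

*(2) There is $\varepsilon>0$ with the following property. For every $\delta\in(0,1)$ there are smooth data $U^0$ satisfying (1.6) and $\|U^0\|_m\le C_m\delta$ for all $m$. Their unique classical solution exists and is smooth on $[0,T^\delta]$, where $T^\delta:=\lambda^{-1}\ln(1/\delta)$. It is bounded in each $H^m$ uniformly in $\delta$, and*

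$$
\|u(T^\delta)\|_{L^1(\Omega)},\ \|w(T^\delta)\|_{L^1(\Omega)}\ge\varepsilon. \tag{1.9}
$$

The weak norm in (1.9) matters, because phase mixing can make derivatives grow even when $W\ge0$.

We say that the equilibrium has *nested flux surfaces* if $\bar B\ne0$ on $\overline\Omega$ and there is $\psi\in C^\infty(\overline\Omega)$ with $D\psi=0$ whose critical set consists of finitely many disjoint smooth closed curves in $\Omega$, along each of which $\nabla^2\psi$ is definite in the normal directions. These curves are the magnetic axes; there may be none.

**Corollary 1.1.** *Every equilibrium with nested flux surfaces satisfies (1.7). Hence the conclusions of Theorem 1.1 hold for it as soon as $W$ takes a negative value.*

The proof of Theorem 1.1 goes as follows. We first derive a Gronwall-type inequality in anisotropic Sobolev spaces (Proposition 2.1), by the methods of [4, 13, 24, 28]. We then show that the resolvent of the force operator preserves smoothness up to the wall, with polynomial bounds (Proposition 2.2). This is the main new step. It unfolds the field lines onto $\Omega\times\mathbb R$, somewhat as the ballooning representation [7] does, and uses exponential weights as in Combes–Thomas [6]. Next we build a smooth linear solution that decays as $t\to-\infty$, and correct it to an exact one (Propositions 2.3 and 2.4). High-order corrections go back to Grenier [12]; see [22] for their use from infinite time. Time translation then gives compatible data and escape times.

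### 1.2. Extensions

Condition (1.7) fails if there is a hyperbolic closed field line, and we do not know whether it can be dropped from Theorem 1.1. Without it we prove a weaker form of instability. We also show that (1.5) is necessary for Theorem 1.1(1).

**Theorem 1.2.** *Assume only (1.2).*

*(1) If (1.5) holds, there is $u^0\in C_c^\infty(\Omega)$ with the following property. For each $K>0$ there are $\varepsilon,\delta_0,C>0$ and times $T^\delta\le C\ln(1/\delta)$, $0<\delta<\delta_0$, such that every classical solution on $[0,T^\delta]$ with data $(\delta u^0,0)$ and*

$$
\sup_{[0,T^\delta]}\big(\|U\|_3+\|1/\rho\|_{L^\infty}\big)\le K \tag{1.10}
$$

*satisfies $\|u(T^\delta)\|_0\ge\varepsilon$. In particular, for no $m$ do all compatible data that are small in $H^m$ generate global solutions that stay small in $H^3$.*

*(2) If $W\ge0$, then zero is the only classical solution on $(-\infty,0]$ with $\|U(t)\|_{C^1(\overline\Omega)}\le Ce^{\lambda t}$ for some $\lambda>0$.*

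The proof of part (1) is a bootstrap argument in the tradition of [10, 14]; see [11] for a discussion of such arguments without a spectral gap. Section 2 proves Theorem 1.1. Section 3 proves Corollary 1.1 and Theorem 1.2, and gives an explicit toroidal example.

## 2. Proof of Theorem 1.1

Fix smooth tangent fields $Z_1,\dots,Z_d$ that generate all smooth tangent fields over $C^\infty(\overline\Omega)$. They act componentwise as derivatives. A *word* is a composition of first-order derivatives.

Let $\mathcal C_a$ be the space of smooth functions on $(-\infty,T]\times\overline\Omega$ with $|\partial_{t,x}^\alpha f|\le C_\alpha e^{at}$ for all $\alpha$, where $T\le0$ is given by the context. Set $\mathcal C_\infty:=\bigcap_a\mathcal C_a$. The notation $\lesssim$ hides a constant. We fix a smooth function $\theta$ with $\theta=1$ on $(-\infty,-1]$ and $\theta=0$ on $[0,\infty)$.

### 2.1. Gronwall-type energy inequality

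Let $\Theta=(\Pi,v,B,S)$, where $\Pi=p+|B|^2/2$ and $S=\ln(p\rho^{-\gamma})$. For $X=(X_\Pi,X_v,X_B,X_S)$ define symmetric matrices $M(\Theta)>0$ and $E$, and an operator $\mathcal D$, by

$$
M(\Theta)X\cdot X=\frac{(X_\Pi-B\cdot X_B)^2}{\gamma p}+\rho|X_v|^2+|X_B|^2+X_S^2,
$$

$$
EX=(0,X_B,X_v,0),\qquad \mathcal DX=(\operatorname{div}X_v,\nabla X_\Pi,0,0).
$$

Put $\mathcal P(\Theta):=M(\Theta)(\partial_t+v\cdot\nabla)-E\,B\cdot\nabla+\mathcal D$. An invertible linear combination of the four evolution equations in (1.1) is

$$
\mathcal F(\Theta):=\mathcal P(\Theta)\Theta+(0,\rho\nabla\Phi,0,0)=0. \tag{2.1}
$$

Let $\nu$ be a smooth extension of $n$. To preserve $B\cdot n=0$ during an iteration we use, as in [28], the zeroth-order term

$$
\mathcal K(\Theta)X:=\big(0,\,0,\,[X_B\cdot(v\cdot\nabla\nu)-X_v\cdot(B\cdot\nabla\nu)]\nu,\,0\big).
$$

Let $\Theta^{\rm a}$ be smooth on $(-\infty,t_0]\times\overline\Omega$, with bounded derivatives, with tangent $v^{\rm a}$ and $B^{\rm a}$, and with values in a compact subset of $\{\Pi>|B|^2/2\}$. Choose $r>0$ so that $\Theta^{\rm a}+V$ stays in such a subset whenever $|V|\le r$.

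For $T\le t_0$, call a smooth $V$ on $(-\infty,T]\times\overline\Omega$ *admissible* if $|V|\le r$, the fields $V_v$ and $V_B$ are tangent, and $V$ vanishes for very negative $t$. For admissible $V$ and $\Theta=\Theta^{\rm a}+V$, consider

$$
(\mathcal P+\mathcal K)(\Theta)V'=R+h(t,x,V),\qquad V'_v\text{ tangent}. \tag{2.2}
$$

Here $R$ is smooth and vanishes for very negative $t$, while $h$ is smooth with bounded derivatives and $h(t,x,0)=0$.

We use the following known result.

**Lemma 2.1** ([13, 23, 24]). *Consider a linear symmetric hyperbolic system with $C^\infty$ coefficients on $[t_1,t_2]\times\overline\Omega$. Suppose that its boundary matrix has constant rank, and that the boundary condition is given by a smooth, time-independent, maximal nonnegative subspace. For each $C^\infty$ source vanishing near $t_1$, there is a unique $C^\infty$ solution vanishing near $t_1$.*

The boundary form of (2.2) is $2X_\Pi X_v\cdot n$. It has rank two, and $\{X_v\cdot n=0\}$ is maximal nonnegative. So (2.2) has a unique smooth solution vanishing for very negative $t$. Moreover, integration by parts gives

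$$
\|X(t)\|_0^2\lesssim\|X(s)\|_0^2+\int_s^t\big(\|X\|_0^2+\|(\mathcal P+\mathcal K)(\Theta)X\|_0^2\big) \tag{2.3}
$$

whenever $X_v$ is tangent. The same estimate proves uniqueness of classical solutions of the MHD problem.

Give $\partial_t,Z_1,\dots,Z_d$ weight one and $\partial_{x_1},\partial_{x_2},\partial_{x_3}$ weight two. Let $[\![V(t)]\!]_m^2$ be the sum of $\|YV(t)\|_0^2$ over all words $Y$ of weight at most $m$. Since $H^2\subset L^\infty$, a word of weight $j$ satisfies $\|YV\|_{L^\infty}\lesssim[\![V]\!]_{j+4}$.

**Proposition 2.1.** *Let $m\ge12$, and let $V$ be admissible with $[\![V]\!]_{m-1}\le K$ on $(-\infty,T]$. Then, for $t\le T$,*

$$
[\![V'(t)]\!]_m^2\le C\int_{-\infty}^t\mathcal E^2\,ds,\qquad
\mathcal E:=[\![V']\!]_m+(1+[\![V']\!]_{m-1})[\![V]\!]_m+[\![R]\!]_m, \tag{2.4}
$$

*where $C$ depends on $m$ and $K$, but not otherwise on $V$, $R$ or $T$.*

*Proof.* We use a partition of unity. In a boundary patch, take coordinates $y$ with $y_3=\operatorname{dist}(x,\partial\Omega)$, and express $V'_v$ in an orthonormal frame whose third vector is $\nabla y_3$. The localized unknown $X$ solves

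$$
\mathcal MX+\Sigma\partial_3X=G,\qquad \mathcal M=M_0\partial_t+\sum_{j=1}^3M_j\partial_j. \tag{2.5}
$$

The $M_j$ are symmetric smooth functions of $(t,y,V)$, and $M_0\ge c>0$. Since $v$ and $B$ are tangent, $M_3(t,y,V(t,y))$ vanishes at $y_3=0$. The matrix $\Sigma$ is constant and symmetric, with $\Sigma X\cdot X=2X_\Pi X_{v,3}$. Thus $P:=\Sigma^2$ is the projection onto these two components.

Let $\mathcal Z=(\partial_t,\partial_1,\partial_2,y_3\partial_3)$. It suffices to consider words $Y=\mathcal Z^\alpha\partial_3^k$ of weight $|\alpha|+2k\le m$. If $a(t,y,V)$ is smooth with bounded derivatives, and $Y_1,Y_2$ have weights at most $m$ with sum at most $m+2$, then

$$
\|(Y_1a)(Y_2V')\|_0\lesssim\mathcal E. \tag{2.6}
$$

Indeed, expand by the chain rule and put the factor of largest weight in $L^2$. All other factors have weight at most $m/2+1\le m-5$, so the norms $[\![\cdot]\!]_{m-1}$ bound them in $L^\infty$. The same argument, with $h(t,x,0)=0$, gives $[\![G]\!]_m\lesssim\mathcal E$.

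We claim that $\|[Y,\mathcal M]X\|_0\lesssim\mathcal E$. Estimate (2.6) covers all terms except $M_3[Y,\partial_3]X$ and the terms $(Y_1M_3)Y_2\partial_3X$ with $Y_1$ of weight one. In these, the coefficient vanishes at $y_3=0$ and has a bounded normal derivative, so it is $O(y_3)$. Multiplication by $y_3$ lowers the weight of a word containing $\partial_3$ by one. This proves the claim.

Since $\mathcal M$ is a combination of the $\mathcal Z$ with bounded coefficients, (2.5) now gives

$$
[\![P\partial_3X]\!]_{m-1}\lesssim\mathcal E. \tag{2.7}
$$

This also bounds $[Y,\Sigma\partial_3]X$. Therefore

$$
(\mathcal M+\Sigma\partial_3)YX=G_Y,\qquad\|G_Y\|_0\lesssim\mathcal E.
$$

If $k=0$, then $YX$ satisfies the boundary condition, and $\frac{d}{dt}\int M_0YX\cdot YX\lesssim\mathcal E^2$.

If $k\ge1$, then (2.7) gives $\|\mathcal ZPYX\|_0\lesssim\mathcal E$, so $\frac{d}{dt}\|PYX\|_0^2\lesssim\mathcal E^2$. The other part $X'=(I-P)YX$ solves

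$$
(I-P)\mathcal MX'=(I-P)(G_Y-\mathcal MPYX).
$$

Its energy identity has no boundary term, because $M_3=0$ there. Hence $\frac{d}{dt}\int M_0X'\cdot X'\lesssim\mathcal E^2$.

In an interior patch every derivative has weight one, and the usual energy identity applies with (2.6). Summing over words and patches and integrating in time gives (2.4). $\square$

### 2.2. Regularity theory for the force operator

Set

$$
\kappa:=\gamma\bar p+|\bar B|^2,\qquad \ell(\xi):=\bar B\cdot D\xi-\xi\cdot\nabla\bar\Pi,\qquad q(\xi):=\ell(\xi)-\kappa\operatorname{div}\xi.
$$

For $w=\mathcal T\xi$ we have $\sigma+\bar B\cdot b=q(\xi)$ and

$$
Db+b\cdot\nabla\bar B=D(D\xi-\bar B\operatorname{div}\xi)-\xi\cdot\nabla(D\bar B)-(\operatorname{div}\xi)D\bar B.
$$

By (1.2), it follows that

$$
\mathcal G\mathcal T\xi=-\nabla q(\xi)+D(D\xi-\bar B\operatorname{div}\xi)-(\operatorname{div}\xi)\nabla\bar\Pi-H\xi. \tag{2.8}
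$$

Integration by parts gives (1.4). The associated symmetric form is

$$
W(\xi,\eta)=\int_\Omega\Big(\big[D\xi\cdot D\eta+H\xi\cdot\eta-\kappa^{-1}\ell(\xi)\ell(\eta)\big]+\kappa^{-1}q(\xi)q(\eta)\Big)=\int_\Omega QJ\xi\cdot J\eta, \tag{2.9}
$$

where $J\xi:=(\xi,D\xi,\operatorname{div}\xi)$ and $Q(x)$ is a smooth real symmetric matrix. We extend $W$ to complex fields as a Hermitian form. By (1.4),

$$
QX\cdot\overline X\ge c|X|^2-C|X_1|^2\qquad\text{for }X=(X_1,X_2,X_3)\in\mathbb C^3\times\mathbb C^3\times\mathbb C. \tag{2.10}
$$

Let $Q^0$ be the matrix of the bracket in (2.9). Its quadratic form in $(X_1,X_2)$ is the minimum over $X_3$ of that of $Q$, so it satisfies the same lower bound.

Let $\mathcal V$ be the closure of the smooth tangent fields in the norm $\|J\xi\|_0$. By (2.10), $W$ is closed and bounded below on $\mathcal V$. It defines a self-adjoint operator $A$ in $L^2(\bar\rho\,dx)$ through $(A\xi,\eta)_{\bar\rho}=-W(\xi,\eta)$. The top of the spectrum of $A$ is the supremum in (1.5). Smooth elements of the domain of $A$ are tangent and satisfy $\bar\rho A\xi=\mathcal G\mathcal T\xi$. None of this uses (1.7).

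**Proposition 2.2.** *Assume (1.7), and put $\varpi(z):=(1+|z|)(1+|\operatorname{Im}z|^{-1})$. For each $m$ there are $C$ and $N$ such that*

$$
\|(z-A)^{-1}f\|_m\le C\varpi(z)^N\|f\|_N\qquad\text{for }z\notin\mathbb R,\ f\in C^\infty(\overline\Omega). \tag{2.11}
$$

*Proof.* Let $\xi=(z-A)^{-1}f$. Let $Q_z$ and $Q_z^0$ be $Q$ and $Q^0$ with $z\bar\rho I$ added to the $X_1$ block. Then $\int Q_zJ\xi\cdot\overline{J\eta}=\int\bar\rho f\cdot\overline\eta$ for all $\eta\in\mathcal V$.

**Step 1. Unfolding the field lines.** Call a smooth function of $(y,\tau)\in\overline\Omega\times\mathbb R$ *tempered* if it and each of its derivatives grow at most polynomially in $\tau$.

The map $\varphi_\tau(y)$ is tempered. Indeed, each higher $y$-derivative solves the variational equation with a source that is polynomial in lower derivatives, and the propagator $\nabla\varphi_{\tau-s}\circ\varphi_s$ obeys (1.7). Derivatives in $\tau$ follow from the flow equation. Since $\det\nabla\varphi_\tau=1$, the matrix $(\nabla\varphi_\tau)^{-1}$ is tempered too.

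For a field $\Xi(y,\tau)\in\mathbb C^3$, put $\Xi^\sharp:=\nabla\varphi_\tau\,\Xi$ and $\mathcal J\Xi:=(\Xi,\partial_\tau\Xi,\operatorname{div}_y\Xi)$. Then

$$
(\Xi^\sharp,\partial_\tau\Xi^\sharp,\operatorname{div}_y\Xi)=\Gamma\mathcal J\Xi
$$

for a tempered matrix $\Gamma$ with tempered inverse. Define

$$
\mathcal Q:=\Gamma^{\rm T}(Q_z\circ\varphi_\tau)\Gamma,\qquad |G|_\epsilon:=\|e^{-\epsilon\langle\tau\rangle}G\|_{L^2(\Omega\times\mathbb R)}.
$$

A *test field* is smooth on $\overline\Omega\times\mathbb R$, tangent for each $\tau$, and compactly supported in $\tau$. Let $\mathcal Y$ be the intersection, over $\epsilon>0$, of the closures of the test fields in the norms $|\mathcal J\cdot|_\epsilon$. We study the problem

$$
\Xi\in\mathcal Y,\qquad\iint(\mathcal Q\mathcal J\Xi-G)\cdot\overline{\mathcal J\Upsilon}\,dy\,d\tau=0\quad\text{for all test fields }\Upsilon. \tag{2.12}
$$

Let $\hat\xi:=(\nabla\varphi_\tau)^{-1}\xi\circ\varphi_\tau$. Since $\varphi_\tau$ preserves volume, $\Gamma\mathcal J\hat\xi=(J\xi)\circ\varphi_\tau$. Approximating $\xi$ in $\mathcal V$ and cutting off in $\tau$ shows that $\hat\xi\in\mathcal Y$.

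Given a test field $\Upsilon$, set $\eta(x,\tau)=\Upsilon^\sharp(\varphi_{-\tau}x,\tau)$. This field is smooth and tangent, and

$$
\Gamma\mathcal J\Upsilon=\big(J\eta+(0,\partial_\tau\eta,0)\big)\circ\varphi_\tau.
$$

After the change of variables $x=\varphi_\tau y$, the term with $\partial_\tau\eta$ integrates to zero, because $Q_zJ\xi$ does not depend on $\tau$. Hence $\hat\xi$ solves (2.12) with

$$
G=(\hat f,0,0),\qquad \hat f:=(\nabla\varphi_\tau)^{\rm T}(\bar\rho f)\circ\varphi_\tau.
$$

The gain is that $D$ has become $\partial_\tau$, which commutes with all derivatives in $y$.

**Step 2. A weighted estimate.** Let $\Xi$ solve (2.12), with $|G|_\epsilon<\infty$ for all $\epsilon>0$. Put $X=\Gamma\mathcal J\Xi$, $\omega=e^{-2\epsilon\langle\tau\rangle}$ and $\mathcal I=\iint\omega\,(Q_z\circ\varphi_\tau)X\cdot\overline X$. Then

$$
|\operatorname{Im}\mathcal I|\ge c|\operatorname{Im}z|\,|X_1|_\epsilon^2,\qquad \operatorname{Re}\mathcal I\ge c|X|_\epsilon^2-C(1+|z|)|X_1|_\epsilon^2.
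$$

Thus $|X|_\epsilon^2\lesssim\varpi(z)|\mathcal I|$.

By density we may take $\Upsilon=\omega\Xi$ in (2.12). We have $\Gamma\mathcal J\Upsilon=\omega X+\omega'(0,X_1,0)$ and $|\omega'|\le2\epsilon\omega$. The additional term does not involve $z$. So, for $\epsilon\le1$,

$$
|\mathcal I|\lesssim\epsilon|X|_\epsilon^2+|\Gamma^{-\rm T}G|_\epsilon|X|_\epsilon.
$$

Let $\epsilon_z:=c_0/\varpi(z)$ with $c_0>0$ small. For $\epsilon\le\epsilon_z$ we obtain $|X|_\epsilon\lesssim\varpi(z)|\Gamma^{-\rm T}G|_\epsilon$. A tempered factor can be absorbed by halving $\epsilon$, at the cost of a power of $\epsilon^{-1}$. Hence

$$
|\mathcal J\Xi|_\epsilon\le C\epsilon^{-N}|G|_{\epsilon/4},\qquad0<\epsilon\le\epsilon_z. \tag{2.13}
$$

Call a function $G$, depending on $(z,f)$, *controlled* if $|G|_\epsilon\le C\epsilon^{-N}\|f\|_N$ for $0<\epsilon\le\epsilon_z$, with $C$ and $N$ independent of $z$, $f$ and $\epsilon$. Multiplication by $z$ or by a tempered function preserves this property. All derivatives of $\hat f$ are controlled.

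**Step 3. Tangential regularity.** We prove the following by induction on $k$: if $\Xi$ solves (2.12), and $YG$ is controlled for all words $Y$ in $Z_1,\dots,Z_d$ of length at most $k$, then so is $Y\mathcal J\Xi$. The case $k=0$ is (2.13).

Assume the assertion for $k$ and the hypothesis for $k+1$. Let $\Psi_s$ be the flow of $Z=Z_i$, and put $\Xi_s=(\nabla\Psi_s)^{-1}\Xi(\Psi_sy,\tau)$. This operation maps the test fields onto themselves and preserves $\mathcal Y$. We have

$$
\operatorname{div}\Xi_s=(\operatorname{div}\Xi)\circ\Psi_s-\Xi_s\cdot\nabla\ln\det\nabla\Psi_s.
$$

So $\mathcal J\Xi_s=L_s\,(\mathcal J\Xi)\circ\Psi_s$ for a smooth invertible matrix $L_s(y)$ with $L_0=I$. By a change of variables, $\Xi_s$ solves (2.12) with $\mathcal Q$ and $G$ replaced by

$$
\mathcal Q_s=\det\nabla\Psi_s\;L_s^{-\rm T}(\mathcal Q\circ\Psi_s)L_s^{-1},\qquad G_s=\det\nabla\Psi_s\;L_s^{-\rm T}\,G\circ\Psi_s.
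$$

Therefore $(\Xi_s-\Xi)/s$ solves (2.12) with the original $\mathcal Q$ and the source

$$
s^{-1}(G_s-G)-s^{-1}(\mathcal Q_s-\mathcal Q)\mathcal J\Xi_s.
$$

As $s\to0$, this source converges in every norm $|\cdot|_\epsilon$ to

$$
G'=ZG+a_0G+(a_1+za_2)\mathcal J\Xi,
$$

with tempered matrices $a_i$. By (2.13), the difference quotients are bounded in every norm $|\mathcal J\cdot|_\epsilon$. Their distributional limit $\Xi'=Z\cdot\nabla\Xi-\Xi\cdot\nabla Z$ thus belongs to $\mathcal Y$ and solves (2.12) with source $G'$.

Apply the induction hypothesis first to $\Xi$, which controls $G'$ to order $k$, and then to $\Xi'$. Since $\mathcal J\Xi'=Z\mathcal J\Xi+\partial_sL_s|_{s=0}\mathcal J\Xi$, the assertion follows for $k+1$.

**Step 4. Normal regularity.** Say that $G$ is *of class $m$* if $YG$ is controlled for every word $Y$ in $\partial_\tau$, the $Z_i$ and the $\partial_{y_j}$ that contains at most $m$ letters $\partial_{y_j}$. The same definition applies over a subset of $\Omega$. If $G$ and $\nabla_yG$ are of class $m$, then $G$ is of class $m+1$.

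Let $\hat q=q(\xi)\circ\varphi_\tau$, which is a tempered combination of the components of $\mathcal J\hat\xi$. We have

$$
\partial_\tau\hat\xi=D\hat\xi-\hat\xi\cdot\nabla\bar B,\qquad\partial_\tau\hat q=D\hat q.
$$

Since $\bar B$ is tangent, Step 3 shows that $\hat\xi$ and $\hat q$ are of class $0$. Over compact subsets of $\Omega$ the $Z_i$ span all directions, so there both functions are smooth and of every class.

For fixed $y$, let $\mathcal L$ be the second-order ordinary differential operator in $\tau$ defined by

$$
\int\mathcal L\Xi\cdot\overline\Upsilon\,d\tau=\int(Q_z^0\circ\varphi_\tau)(\Xi^\sharp,\partial_\tau\Xi^\sharp)\cdot\overline{(\Upsilon^\sharp,\partial_\tau\Upsilon^\sharp)}\,d\tau.
$$

In (2.9), $\kappa^{-1}q(\eta)=\kappa^{-1}\ell(\eta)-\operatorname{div}\eta$. Hence (2.12) and the definition of $q$ give

$$
\mathcal L\hat\xi+\nabla_y\hat q=a_3\hat q+a_4\partial_\tau\hat q+\hat f,\qquad
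\operatorname{div}_y\hat\xi=a_5\cdot\hat\xi+a_6\cdot\partial_\tau\hat\xi+a_7\hat q, \tag{2.14}
$$

with tempered coefficients.

Suppose that $\hat\xi$ and $\hat q$ are of class $m$. The first equation shows that $\hat q$ is of class $m+1$. On a neighborhood of a boundary patch $O$, choose a smooth orthonormal frame $e_1,e_2,e_3$ with $e_3=n$ on $\partial\Omega$, and write $\hat\xi=\sum c_je_j$. The derivatives $e_1\cdot\nabla$ and $e_2\cdot\nabla$ are tangential. So the second equation shows that $c_3$ is of class $m+1$ over $O$.

The $e_1$ and $e_2$ components of the first equation now form a system

$$
\mathcal L'c=g,\qquad c=(c_1,c_2),\qquad(\mathcal L'c)_i:=e_i\cdot\mathcal L(c_1e_1+c_2e_2),
$$

where $g$ is of class $m+1$ over $O$.

The operator $\mathcal L'$ contains no derivative in $y$. Its form is a restriction of the form of $\mathcal L$, and $Q^0$ satisfies (2.10). Step 2 therefore applies to $\mathcal L'$ over any open $O'\subset O$, with constants independent of $O'$. It shows that $\mathcal L'\tilde c=G_0+\partial_\tau G_1$ implies

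$$
|(\tilde c,\partial_\tau\tilde c)|_\epsilon\le C\epsilon^{-N}|(G_0,G_1)|_{\epsilon/4}\quad\text{over }O',\qquad 0<\epsilon\le\epsilon_z,
$$

provided these norms are finite for all $\epsilon>0$.

Let $Y$ be a word with at most $m+1$ letters $\partial_{y_j}$. Then $\mathcal L'Yc=Yg+G_0+\partial_\tau G_1$. Here $G_0$ and $G_1$ are tempered combinations of $Y'c$, $zY'c$ and $\partial_\tau Y'c$, with $Y'$ a proper subword of $Y$. All norms are finite if $O'\Subset\Omega$. Apply the estimate there and let $O'$ exhaust $O$. Induction on the length of $Y$ shows that $Yc$ and $\partial_\tau Yc$ are controlled. Thus $\hat\xi$ is of class $m+1$.

Consequently all derivatives of $\hat\xi$ are controlled. For $\tau\in[0,1]$ we have $\|\xi\|_m\lesssim\|\hat\xi(\cdot,\tau)\|_m$. Integrating over this interval and taking $\epsilon=\epsilon_z$ gives (2.11). $\square$

### 2.3. Construction of compatible initial data

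We begin with a substitute for a growing mode.

**Proposition 2.3.** *There is $U_1=(u_1,w_1)\in\mathcal C_\lambda$, with $u_1$ and $b_1$ tangent, such that $\mathbb LU_1=0$ and*

$$
\|u_1(t)\|_0,\ \|w_1(t)\|_0\ge ce^{\Lambda t}\qquad(t\le0). \tag{2.15}
$$

*Proof.* Let $g$ be smooth and supported in a fixed compact interval. The Helffer–Sjöstrand formula [8, §2.2] reads

$$
g(A)=-\frac1\pi\int_{\mathbb C}\bar\partial\tilde g(z)\,(z-A)^{-1}\,d^2z.
$$

For any given $N$, the compactly supported extension $\tilde g$ can be chosen with $|\bar\partial\tilde g|\lesssim\|g\|_{C^{N+1}}|\operatorname{Im}z|^N$. By (2.11),

$$
\|g(A)f\|_m\lesssim\|g\|_{C^{N+1}}\|f\|_N,\qquad N=N(m).
$$

Choose a real $\chi\in C_c^\infty((\lambda^2,\infty))$ with $\chi(\Lambda^2)=1$. Since $\Lambda^2$ lies in the spectrum, $\chi(A)\ne0$. Hence $\chi(A)f\ne0$ for some real $f\in C_c^\infty(\Omega)$. Put

$$
\xi(t)=g_t(A)f,\qquad g_t(\mu)=e^{t\sqrt\mu}\chi(\mu).
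$$

For $t\le0$, all derivatives of $g_t(\mu)$ in $(t,\mu)$ are $O(e^{\lambda t})$. Thus $\xi\in\mathcal C_\lambda$ is tangent and $\xi_{tt}=A\xi$. So $U_1:=(\xi_t,\mathcal T\xi)$ solves $\mathbb LU_1=0$. The field $b_1$ is tangent, because the Lie bracket of tangent fields is tangent.

The spectral theorem gives $\|u_1\|_0\gtrsim\|\xi\|_0\gtrsim e^{\Lambda t}$ and $-W(\xi)\gtrsim\|\xi\|_0^2$. By (2.10), $\|J\xi\|_0\lesssim\|\xi\|_0$. Integration by parts gives

$$
-W(\xi)=\int\xi\cdot\mathcal Gw_1\lesssim\|J\xi\|_0\|w_1\|_0.
$$

Hence $\|w_1\|_0\gtrsim\|\xi\|_0$. $\square$

The corrections will solve the following linear problem.

**Lemma 2.2.** *Let $\Lambda<a'<a$, and let $F=(F_1,F_2)\in\mathcal C_a$, where the magnetic component of $F_2$ is tangent. Then $\mathbb LU=F$ has a solution $U\in\mathcal C_{a'}$ with $u$ and $b$ tangent.*

*Proof.* We first show that

$$
\big\|((a'+i\omega)^2-A)^{-1}f\big\|_m\lesssim\langle\omega\rangle^N\|f\|_N,\qquad\omega\in\mathbb R. \tag{2.16}
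$$

Away from $\omega=0$ this follows from (2.11). Put $z_0=a'^2$ and $r_0=(z_0-\Lambda^2)/2$. For $\eta\in C_c^\infty(\Omega)$ and $|\alpha|\le m$, the function

$$
\big((z-z_0)^2-r_0^2\big)^N\int_\Omega(z-A)^{-1}f\cdot\partial^\alpha\eta
$$

is holomorphic near the disc $|z-z_0|\le r_0$. On its boundary, $|(z-z_0)^2-r_0^2|=2r_0|\operatorname{Im}z|$, so (2.11) bounds the function by $C\|f\|_N\|\eta\|_0$. The maximum principle gives $\|(z-A)^{-1}f\|_m\lesssim\|f\|_N$ for $|z-z_0|\le r_0/2$. This proves (2.16).

Extend $f:=\bar\rho^{-1}(\partial_tF_1+\mathcal GF_2)$ smoothly to all times, with $f=0$ for $t\ge1$. Then $e^{-a't}f$ is a Schwartz function of $t$ with values in every $H^m$. Let $\tilde f$ be its Fourier transform, and set

$$
u(t)=\operatorname{Re}\frac1{2\pi}\int_{\mathbb R}e^{(a'+i\omega)t}\big((a'+i\omega)^2-A\big)^{-1}\tilde f(\omega)\,d\omega,\qquad w(t)=\int_{-\infty}^t(\mathcal Tu+F_2)\,ds.
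$$

By (2.16), $U\in\mathcal C_{a'}$. Both $u$ and $b$ are tangent, and $u_{tt}=Au+f$. Thus $\bar\rho u_t-\mathcal Gw-F_1$ is constant in time. It tends to zero as $t\to-\infty$, so it vanishes. $\square$

**Proposition 2.4.** *For some $T\le0$, the MHD problem has a smooth solution $U$ on $(-\infty,T]\times\overline\Omega$ with $U-U_1\in\mathcal C_{\lambda+\Lambda/2}$. In particular, for every $t\le T$, the corrected data $U(t)$ satisfy (1.6).*

*Proof.* **Step 1. Corrections of all orders.** Let $a_j=\lambda+(j-1)\Lambda/2$, so that $\Lambda<a_{j+1}<a_j+\lambda$ for $j\ge1$. Write $U^{(j)}=U_1+\dots+U_j$ and $U^{(0)}=0$.

Suppose that $U_i\in\mathcal C_{a_i}$ has been constructed for $i\le j$, with $u_i$ and $b_i$ tangent. The expression $\mathcal N$ is a polynomial in $U$ and its first derivatives, without constant or linear terms. Hence $\mathcal N(U^{(j)})-\mathcal N(U^{(j-1)})\in\mathcal C_{a_j+\lambda}$, and its magnetic component is tangent. Lemma 2.2 gives $U_{j+1}\in\mathcal C_{a_{j+1}}$ with

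$$
\mathbb LU_{j+1}=\mathcal N(U^{(j)})-\mathcal N(U^{(j-1)}).
$$

Summing, we have $\mathbb LU^{(j)}=\mathcal N(U^{(j-1)})$.

Choose $t_j\to\infty$ so fast that $|\partial^\alpha_{t,x}(\theta(t+t_j)U_j)|\le2^{-j}e^{(a_j-1)t}$ for $|\alpha|\le j$, and put

$$
U^{\rm a}:=U_1+\sum_{j\ge2}\theta(t+t_j)U_j.
$$

Then $U^{\rm a}-U^{(j)}\in\mathcal C_{a_{j+1}}$ for every $j\ge1$. Therefore $\mathbb LU^{\rm a}-\mathcal N(U^{\rm a})\in\mathcal C_\infty$.

For $t\le t_0$, with $t_0$ sufficiently negative, $U^{\rm a}$ defines a state $\Theta^{\rm a}$ as in Section 2.1, and $R:=-\mathcal F(\Theta^{\rm a})\in\mathcal C_\infty$.

**Step 2. An iteration for the remainder.** The functions $R_k:=(1-\theta(t+k))R$, $k\ge1$, are bounded in every $\mathcal C_a$, uniformly in $k$. Fix $k$. Starting from $V_0=0$, put $\Theta_j=\Theta^{\rm a}+V_j$ and solve

$$
(\mathcal P+\mathcal K)(\Theta_j)(V_{j+1}-V_j)=R_k-R-\mathcal F(\Theta_j), \tag{2.17}
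$$

with $(V_{j+1})_v$ tangent and $V_{j+1}=0$ for $t\le-k-1$. This is (2.2) with source $R_k$ and

$$
h(t,x,V)=\mathcal F(\Theta^{\rm a})-\mathcal F(\Theta)+(\mathcal P+\mathcal K)(\Theta)V,\qquad\Theta=\Theta^{\rm a}+V.
$$

The derivatives of $V$ cancel in $h$, and $h(t,x,0)=0$. So (2.17) can be solved whenever $V_j$ is admissible.

We check that $(V_{j+1})_B$ is tangent. If $v$ and $B$ are tangent, so is the $B$-component of $\mathcal F(\Theta)$, since it is the sum of $B_t+v\cdot\nabla B-B\cdot\nabla v$ and a multiple of $B$. Hence the right side of (2.17) has a tangent $B$-component. Let $X=V_{j+1}-V_j$. By the definition of $\mathcal K$, the normal part of this component of (2.17) reads

$$
(\partial_t+v\cdot\nabla)(X_B\cdot\nu)-B\cdot\nabla(X_v\cdot\nu)=0\quad\text{on }\partial\Omega,
$$

where $v$ and $B$ are those of $\Theta_j$. The second term vanishes. So $X_B\cdot n$ is transported along the wall and remains zero.

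**Step 3. Uniform bounds.** If $V_j$ is admissible and $[\![V_j]\!]_{12}\le1$, then (2.4) gives

$$
[\![V_{j+1}(t)]\!]_m^2\le c_m\int_{-\infty}^t\big([\![V_{j+1}]\!]_m^2+[\![V_j]\!]_m^2+[\![R_k]\!]_m^2\big)\,ds \tag{2.18}
$$

for $m=12$, with $c_{12}$ independent of $j$, $k$ and $T$.

Put $a=3c_{12}$. Choose $T\le t_0$ so negative that $[\![R_k]\!]_{12}^2\le e^{at}$ for all $k$ and all $t\le T$, and that $[\![V]\!]_{12}^2\le e^{aT}$ implies $|V|\le r$. If $[\![V_j]\!]_{12}^2\le e^{at}$ for $t\le T$, Gronwall's inequality gives

$$
[\![V_{j+1}(t)]\!]_{12}^2\le\frac{2c_{12}}{a-c_{12}}e^{at}=e^{at}.
$$

Thus all iterates exist and are admissible on $(-\infty,T]$.

Now let $m>12$, and suppose that $[\![V_j]\!]_{m-1}$ is bounded uniformly in $j$, $k$ and $t\le T$. Then (2.18) holds for this $m$. Given any $a\ge3c_m$, choose $C$ with $[\![R_k]\!]_m^2\le Ce^{at}$. The same induction on $j$ gives $[\![V_j]\!]_m^2\le Ce^{at}$. Hence the iterates are bounded in every $\mathcal C_a$, uniformly in $j$ and $k$, on the same interval $(-\infty,T]$.

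**Step 4. Convergence.** Let $X_j=V_{j+1}-V_j$. Subtracting consecutive equations of the form (2.2) gives $|(\mathcal P+\mathcal K)(\Theta_j)X_j|\lesssim|X_{j-1}|$. By (2.3) and Gronwall's inequality,

$$
\|X_j(t)\|_0^2\le C(k)\int_{-k-1}^t\|X_{j-1}\|_0^2\,ds.
$$

So $V_j$ converges in $L^2$, uniformly in time, and by Step 3 it converges with all derivatives. Its limit $V^k$ solves $\mathcal F(\Theta^{\rm a}+V^k)=R_k-R$.

By the Arzelà–Ascoli theorem, a subsequence of $V^k$ converges locally, with all derivatives, to some $V\in\mathcal C_\infty$. The state $\Theta^{\rm a}+V$ solves (2.1), and its $v$ and $B$ are tangent. The corresponding perturbation satisfies $U-U^{\rm a}\in\mathcal C_\infty$, so $U-U_1\in\mathcal C_{a_2}$.

Finally, the induction and mass equations give $(\partial_t+v\cdot\nabla)(\rho^{-1}\operatorname{div}B)=0$. Since $\operatorname{div}B\to0$ uniformly as $t\to-\infty$, we have $\operatorname{div}B=0$. Differentiating $u\cdot n=0$ in time gives (1.6). $\square$

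### 2.4. Error estimates and escape times

By Proposition 2.4,

$$
\|U(t)-U_1(t)\|_m\lesssim e^{(\lambda+\Lambda/2)t}=o(e^{\Lambda t})\qquad\text{as }t\to-\infty.
$$

Together with Proposition 2.3, this gives (1.8) on some interval $(-\infty,T']$. Translating $T'$ to $0$ proves part (1).

Let $\varepsilon:=\min\{\|u(0)\|_{L^1},\|w(0)\|_{L^1}\}>0$. The solution $U(t-T^\delta)$ is smooth on $[0,T^\delta]$ and bounded by $C_m$ in $H^m$. Its initial data satisfy (1.6) and $\|U(-T^\delta)\|_m\le C_m\delta$. At $t=T^\delta$ it equals $U(0)$, which gives (1.9). Theorem 1.1 is proved. $\square$

## 3. Instability of toroidal and general equilibria

### 3.1. Proof of Corollary 1.1

Near a magnetic axis on which $\psi=\psi_*$, both $|\nabla\psi|^2$ and $|\psi-\psi_*|$ are comparable to the squared distance from the axis. Each axis therefore has an invariant tubular neighborhood in which $|\nabla\psi|^2$ is comparable to the conserved quantity $|\psi-\psi_*|$. Outside these neighborhoods, $|\nabla\psi|$ is bounded above and below. Hence $|\nabla\psi(\varphi_\tau x)|$ and $|\nabla\psi(x)|$ are comparable, uniformly in $x$ and $\tau$.

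Off the axes, use the orthonormal frame

$$
e_1=\bar B/|\bar B|,\qquad e_3=\nabla\psi/|\nabla\psi|,\qquad e_2=e_3\times e_1.
$$

Differentiating $D\psi=0$ gives $|D\nabla\psi|\lesssim|\nabla\psi|$, so each $De_i$ is bounded. In this frame the variational equation of the flow has uniformly bounded coefficients.

The flow preserves $\bar B$ and $d\psi$. So the matrix of $\nabla\varphi_\tau(x)$ in the frame is upper triangular, and so is the coefficient matrix. The first and third diagonal entries of $\nabla\varphi_\tau(x)$ are

$$
|\bar B(\varphi_\tau x)|/|\bar B(x)|\qquad\text{and}\qquad|\nabla\psi(x)|/|\nabla\psi(\varphi_\tau x)|,
$$

and its determinant is one. All three diagonal entries are therefore bounded above and below.

Solving for the third, second and first components in turn gives the bounds $O(1)$, $O(\langle\tau\rangle)$ and $O(\langle\tau\rangle^2)$. By continuity, (1.7) holds on $\overline\Omega$ with $N=2$. $\square$

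**Remark 3.1.** The hypotheses of Corollary 1.1 are met by explicit tokamak equilibria of Solov'ev type [26]. In cylindrical coordinates $(r,\phi,x_3)$, let

$$
\psi=r^2x_3^2+(r^2-1)^2/4,\qquad\Omega=\{\psi<\psi_0\},\qquad0<\psi_0<1/4,
$$

$$
\bar B=r^{-1}(-\partial_3\psi\,e_r+Ie_\phi+\partial_r\psi\,e_{x_3}),\qquad\bar p=2-4\psi,\qquad\Phi=0,
$$

with a constant $I$ and any smooth $\bar\rho>0$. Then $\operatorname{curl}\bar B=-4re_\phi$, and (1.2) holds. For $I\ne0$ the equilibrium has nested flux surfaces.

For $I=0$ we have $\partial_3^2\bar\Pi=-4$ on the circle $\{\psi=0\}$. Take a cutoff $\chi$ with $\chi(0)=1$ and small support. The fields

$$
\xi_k=\chi(\psi)\cos(k\phi)\,e_{x_3}-k^{-1}r\,\partial_3(\chi(\psi))\sin(k\phi)\,e_\phi
$$

are divergence-free and compactly supported, and $D\xi_k=O(1/k)$. Thus

$$
W(\xi_k)=\frac12\int_\Omega\chi(\psi)^2\,\partial_3^2\bar\Pi+O(1/k)<0
$$

for large $k$. This is the linear mechanism of [21, 27]. For fixed $k$ the inequality persists for small $I\ne0$, so these equilibria are nonlinearly unstable.

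### 3.2. Proof of Theorem 1.2

**Lemma 3.1.** *Let $a>0$ and $A\le a^2$. Every classical solution on $[0,T]$ satisfies*

$$
\|u(t)-\cosh(t\sqrt A)u(0)\|_0\lesssim e^{at}\|w(0)\|_0+\int_0^te^{a(t-s)}\|\mathcal N\|_0\,ds, \tag{3.1}
$$

$$
\|U(t)\|_0\lesssim\|U(0)\|_0+\int_0^t(\|u\|_0+\|\mathcal N\|_0)\,ds, \tag{3.2}
$$

*with constants depending only on $a$ and the equilibrium.*

*Proof.* For $\eta\in\mathcal V$, integration by parts turns $\int\mathcal Gw\cdot\eta$ into

$$
\langle w,\eta\rangle:=\int_\Omega\Big((\sigma+\bar B\cdot b)\operatorname{div}\eta-b\cdot D\eta+(b\cdot\nabla\bar B-\varrho\nabla\Phi)\cdot\eta\Big).
$$

This pairing is bounded by $C\|w\|_0\|J\eta\|_0$. A tangent $C^1$ field $u$ is an $H^1$ limit of smooth tangent fields. So $u\in\mathcal V$ and $\langle\mathcal Tu,\eta\rangle=-W(u,\eta)$.

For real $\eta_0$ with bounded spectral support, put

$$
\eta(s)=\cosh((t-s)\sqrt A)\eta_0,\qquad\tilde\eta(s)=\frac{\sinh((t-s)\sqrt A)}{\sqrt A}\eta_0.
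$$

Both operators are entire functions of $A$. The spectral theorem and (2.10) give $\|\eta\|_0+\|J\tilde\eta\|_0\lesssim e^{a(t-s)}\|\eta_0\|_0$. Since $\eta'=-A\tilde\eta$ and $\tilde\eta'=-\eta$, equations (1.3) yield

$$
\frac d{ds}\big((u,\eta)_{\bar\rho}+\langle w,\tilde\eta\rangle\big)=\int_\Omega\mathcal N_1\cdot\eta+\langle\mathcal N_2,\tilde\eta\rangle.
$$

Integration in $s$ and duality give (3.1).

For (3.2), differentiate the positive definite quadratic energy

$$
\int_\Omega\Big(\bar\rho|u|^2+\frac{\sigma^2}{\gamma\bar p}+|b|^2+\Big(\varrho-\frac{\bar\rho\sigma}{\gamma\bar p}\Big)^2\Big).
$$

The linear terms that contain derivatives of $U$ cancel after integration by parts. The remaining linear terms are products of $u$ and $w$. So the derivative is $O\big(\|U\|_0(\|u\|_0+\|\mathcal N\|_0)\big)$, and (3.2) follows. $\square$

If $1/\rho$ and $\|U\|_{C^1(\overline\Omega)}$ are bounded, the momentum equation gives $|u_t|\lesssim\|U\|_{C^1(\overline\Omega)}$. Hence

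$$
\|\mathcal N\|_0\lesssim\|U\|_{C^1(\overline\Omega)}\|U\|_0. \tag{3.3}
$$

*Proof of part (1).* Fix $\lambda\in(6\Lambda/7,\Lambda)$, and let $P_\lambda$ be the spectral projection of $A$ for $[\lambda^2,\Lambda^2]$. Choose a real $u^0\in C_c^\infty(\Omega)$ with $P_\lambda u^0\ne0$. The data $(\delta u^0,0)$ vanish near the wall, so they satisfy (1.6). Put

$$
y(t):=\delta\|e^{t\sqrt A}P_\lambda u^0\|_{L^2(\bar\rho\,dx)}.
$$

The spectral theorem gives, for $0\le s\le t$,

$$
y(s)\le e^{-\lambda(t-s)}y(t),\qquad\tfrac12y(t)\le\delta\|\cosh(t\sqrt A)u^0\|_{L^2(\bar\rho\,dx)}\lesssim y(t). \tag{3.4}
$$

Under (1.10), the inequality $\|U\|_{C^1}\lesssim\|U\|_0^{1/6}\|U\|_3^{5/6}$ and (3.3) give $\|\mathcal N\|_0\le C_K\|U\|_0^{7/6}$.

Suppose that $\|U\|_0\le C_1y$ on $[0,t]$. Use Lemma 3.1 with $a=\Lambda<7\lambda/6$, together with (3.4). On $[0,t]$ we obtain

$$
\|u(s)-\delta\cosh(s\sqrt A)u^0\|_0\le C_K'(C_1y(s))^{7/6},\qquad\|U(s)\|_0\le C_0y(s)+C_K'(C_1y(s))^{7/6}.
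$$

Here $C_0$ is independent of $C_1$, $K$ and $\delta$, and we may assume $\|U(0)\|_0\le C_0y(0)$.

Take $C_1=2C_0$. By continuity, these bounds persist as long as $y\le\varepsilon_0$, for a small $\varepsilon_0=\varepsilon_0(K)$. For small $\delta$, define $T^\delta$ by $y(T^\delta)=\varepsilon_0$. By (3.4), $T^\delta\lesssim\ln(1/\delta)$. If $\varepsilon_0$ is small enough, the first bound and (3.4) give $\|u(T^\delta)\|_{L^2(\bar\rho\,dx)}\ge\varepsilon_0/4$. $\square$

*Proof of part (2).* Now $A\le0$, so Lemma 3.1 applies with $a=\lambda/2$. Combine (3.1) and (3.2), and send the initial time to $-\infty$. With (3.3), this gives

$$
\|U(t)\|_0\lesssim\int_{-\infty}^te^{\lambda(t-s)/2}e^{\lambda s}\|U(s)\|_0\,ds.
$$

The finite quantity $y(t)=\sup_{s\le t}e^{-\lambda s}\|U(s)\|_0$ therefore satisfies $y(t)\lesssim e^{\lambda t}y(t)$. So $U$ vanishes for very negative $t$, and by uniqueness it vanishes for all $t\le0$. $\square$
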